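# Canonical bases, R-matrices and the flag manifold over the semifield $\mathbf Z$

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** We fix a pinned simply connected semisimple group $G$ over $\mathbf C$. We write $i\in I$ for its simple coroots, $i'$ for its simple roots, $y_i(t)=\exp(tf_i)$ for the negative root homomorphisms and $U^-$ for the group they generate. Let $\mathbf B$ be Lusztig's canonical basis of the enveloping algebra of $\mathrm{Lie}\,U^-$ [L90], [L93]. Choose a reduced expression $\mathbf i=(i_1,\dots,i_m)$ of the longest element of the Weyl group. Define $P_b\in\mathbf Z[t_1,\dots,t_m]$ by
$$\sum_{c\in\mathbf N^m}t^c f_{i_1}^{(c_1)}\cdots f_{i_m}^{(c_m)}=\sum_{b\in\mathbf B}P_b(t)\,b .$$
Let $\Pi(b)$ be the Newton polytope of $P_b$. For $h\in\mathbf Z^m$ we set
$$[h:b]=\min_{c\in\Pi(b)}h\cdot c .$$

For simply laced $G$, Lusztig [L19] constructed a flag manifold $\mathcal B(\mathbf Z)$ over the semifield $(\mathbf Z,\min,+)$; Bao and He [BH] extended this to all semifields. Let $V$ be a simple $G$-module with regular highest weight $\lambda$, and regard its canonical basis $\beta$ as a subset of $\mathbf B$. Let $K\subset\mathbf R(\varepsilon)$ consist of the functions which are positive for small $\varepsilon>0$. Let $V^\bullet(K)$ be the set of points of the cone of highest weight vectors whose coordinates lie in $K\cup\{0\}$. Replacing each coordinate by its order of vanishing at $\varepsilon=0$ gives a set $V^\bullet(\mathbf Z)$. Its nonzero elements, up to scaling, form $\mathcal B(\mathbf Z)$. The largest piece of $\mathcal B(\mathbf Z)$ consists of the vectors $([h:b])_{b\in\beta}$, $h\in\mathbf Z^m$.

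The canonical basis thus meets $\mathcal B(\mathbf Z)$ twice. It indexes the coordinates, and it is itself indexed by points of the flag manifold over $\mathbf Z$ of the Langlands dual group [L97], [L22]. We show that these two roles are dual to each other, and we determine what the coordinates measure.

By an *order* on $\mathbf Z^m$ we mean a total order compatible with addition.

**Theorem 0.2.** (a) *For every order on $\mathbf Z^m$, the polynomials $P_b$ ($b\in\mathbf B$) have distinct leading exponents. Their leading coefficients are $\pm1$, and are $1$ if $G$ is simply laced.*

(b) *For $b\in\mathbf B$ and $n\ge1$ there is a unique $b^{(n)}\in\mathbf B$ with $\Pi(b^{(n)})=n\Pi(b)$.*

(c) *Let $G$ be simply laced, let $\mathcal O\subset\mathbf R(\varepsilon)$ be the local ring at $0$, and let $\xi\in V^\bullet(\mathbf Z)$. The elements of $V^\bullet(K)$ lying over $\xi$ generate the $\mathcal O$-module $\bigoplus_{b\in\beta,\ \xi_b\ne\infty}\varepsilon^{\xi_b}\mathcal O\,b$.*

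In particular, the monomials $f_{i_1}^{(c_1)}\cdots f_{i_m}^{(c_m)}$ with $c$ in any given half-space span a subspace which is spanned by a subset of $\mathbf B$.

**0.3.** Let $G^\vee$ be the simply connected group with the dual root system and let $\mathbf B^\vee$ be its canonical basis. For $c,a\in\mathbf R^m$ we set
$$\{c,a\}=\sum_kc_ka_k+\sum_{k<l}\langle i_k,i'_l\rangle c_ka_l .$$
Let $a^+(b)$ be the vertex of $\Pi(b)$ obtained by maximizing $a_1$, then $a_2$, and so on. Let $a^-(b)$ be the vertex obtained by maximizing $a_m$, then $a_{m-1}$, and so on. For $b\in\mathbf B$, $b'\in\mathbf B^\vee$ define $h^+(b),h^-(b')\in\mathbf Z^m$ by
$$h^+(b)\cdot c=-\{c,a^+(b)\},\qquad h^-(b')\cdot a=-\{a^-(b'),a\}.$$
We view $h^+(b)$ as a point of the flag manifold of $G^\vee$ over $\mathbf Z$, and $h^-(b')$ as a point of that of $G$. (The $a^\pm$ are the string parameters [BZ]. By [MG], $h^+$ is Lusztig's parametrization, up to a translation and the involution exchanging highest and lowest weights. We shall not use this.)

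**Theorem 0.4.** *For all $b\in\mathbf B$, $b'\in\mathbf B^\vee$ we have $[h^+(b):b']=[h^-(b'):b]$.*

**0.5.** Let $G$ be simply laced. Then $\mathbf B$ indexes the simple modules $L_b$ of the quiver Hecke algebras. For simple modules $M,N$ there is an intertwining operator, or R-matrix, $M_z\circ N\to N\circ M_z$, depending rationally on $z$. Let $d(M,N)$ be the order of its pole at $z=0$ (see 3.1). This is the invariant $\widetilde\Lambda(M,N)$ of [KKKO].

**Theorem 0.6.** *For all $b,b'\in\mathbf B$ we have*
$$d(L_b,L_{b'})=-[h^+(b):b']=\max_{c\in\Pi(b')}\{c,a^+(b)\}.$$

So the point of $\mathcal B(\mathbf Z)$ attached to $b$ can be defined without reduced expressions: up to sign, its coordinates are the pole orders of the R-matrices of $L_b$. Neither module is assumed to be real (a simple module $M$ is real if $M\circ M$ is simple). The formula also holds in positive characteristic and, in the form 5.3(a), for every symmetric Kac–Moody algebra.

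**0.7.** A symmetry as in 0.4 is part of the duality conjectures of Fock and Goncharov [FG]. For theta functions, the analogues of 0.2(a) and 0.4 were conjectured in [GHKK, 9.8, 9.11] and proved in [CMMM]. For generic bases the symmetry is known for acyclic quivers, and when one element is a cluster variable [F]. Blum and Liu [BL] show that some basis with the independence property of 0.2(a) exists on affine log Calabi–Yau varieties, and that its tropicalization is unique. These results do not cover $\mathbf B$, which is in general not dual to the theta basis. For $\mathbf B$, distinct leading exponents were known for special orders: the lexicographic ones [BZ], [Kl], and the dominance orders of seeds [KK].

In the language of cluster algebras, Theorem 0.6 was proved by Cao [C] when one module corresponds to a cluster monomial. For arbitrary pairs the inequality $\ge$ is due to Cao, Fujita and Murakami [CFM]. In type $A$, Droschl [D1] conjectures that the pole order is a generic dimension of Hom over the preprojective algebra, and proves this when one component is rigid [D2]. We do not address that conjecture.

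The proofs rest on a way of factoring permutations (2.1) and on a Frobenius operation on simple modules (§4). The idea of detecting poles by a diagonal entry of the R-matrix, used in §3, comes from the theory of Yangians [GW], [HZ]. Strands of thickness $p$ were used by Qi [Q] to categorify the quantum Frobenius map of $\mathfrak{sl}_2$. We combine them with the Brauer homomorphism, in the spirit of [Lo].

## Contents

1. Quiver Hecke algebras.
2. Leading exponents.
3. The intertwining operator.
4. A Frobenius operation.
5. Poles and reciprocity.
6. The non-simply laced case.

## 1. Quiver Hecke algebras

**1.1.** Until §6 we take $G$ simply laced and write $i\cdot j=\langle i,j'\rangle$. Let $\mathbf k$ be $\mathbf Q$ or $\mathbf F_p$. Choose integers $\eta_{ij}$ with $\eta_{ij}+\eta_{ji}=-i\cdot j$, and with $\eta_{ij}\ge0$ for $i\ne j$. Thus $\eta_{ii}=-1$.

Let $\hat R_n$ be the semidirect product of $\bigoplus_{\mathbf j\in I^n}\mathbf k(x_1,\dots,x_n)1_{\mathbf j}$ with $S_n$. We write $s_r=(r,r+1)$, and $|w|$ for the length of $w\in S_n$. Set
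$$\varphi_w1_{\mathbf j}=w\prod_{r<r',\ w(r)>w(r')}(x_{r'}-x_r)^{\eta_{j_rj_{r'}}}1_{\mathbf j},\qquad
\tau_r1_{\mathbf j}=\varphi_{s_r}1_{\mathbf j}+\frac{\delta_{j_r,j_{r+1}}}{x_{r+1}-x_r}1_{\mathbf j}.$$
We have $\varphi_{ww'}=\varphi_w\varphi_{w'}$ when the lengths add.

The quiver Hecke algebra $R_n$ [KL], [R] is the subalgebra generated by the elements $1_{\mathbf j}$, $x_r$, $\tau_r1_{\mathbf j}$. These have degrees $0$, $2$, $-j_r\cdot j_{r+1}$. Adding one scalar to all the $x_r$ is an automorphism of $R_n$ which fixes the $\tau_r$. Unless otherwise stated, modules are graded and finite dimensional, and shifts of the grading are ignored. The $x_r$ act nilpotently on such modules.

**1.2.** We recall some facts from [KL], [R]. Define $\tau_w$ using a reduced expression of $w$. Let $R^{\le l}$ be the span of the products of generators with at most $l$ factors $\tau_r$, and let $R^{<l}=R^{\le l-1}$.

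(a) *$R^{\le l}$ is a free right module over $\bigoplus_{\mathbf j}\mathbf k[x_1,\dots,x_n]1_{\mathbf j}$ with basis $\tau_w$, $|w|\le l$. If $|ww'|=|w|+|w'|$, then $\tau_w\tau_{w'}-\tau_{ww'}\in R^{<|ww'|}$.*

(b) *For a constant word $\mathbf j$, the algebra $H_n=1_{\mathbf j}R_n1_{\mathbf j}$ is a matrix algebra of size $n!$ over the symmetric polynomials, and it contains $S_n$. If $\omega\in S_n$ is the longest element and $\Delta=\prod_{r<r'}(x_{r'}-x_r)$, then $\tau_\omega=\pm(\sum_ww)\Delta^{-1}$ in $H_n$. The right ideal $\tau_\omega H_n$ is generated by an idempotent of degree $0$.*

(c) *If $M$ is simple, then $R_n\to\mathrm{End}_{\mathbf k}(M)$ is surjective, and $M$ has a nondegenerate bilinear form for which the $1_{\mathbf j},x_r,\tau_r$ are self-adjoint.*

For an $R_n$-module $M$ and an $R_{n'}$-module $N$, the induced $R_{n+n'}$-module is $M\circ N=\bigoplus_w\tau_w(M\otimes N)$. Here $w$ runs over the *shuffles*, that is, the permutations which are increasing on $[1,n]$ and on $[n+1,n+n']$. For a shuffle, $\tau_w$ does not depend on the reduced expression.

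**1.3.** Let $\mathbf i=(i_1,\dots,i_m)$ be any sequence in $I$. For $c\in\mathbf N^m$ let $\mathbf i^c$ be the word $i_1^{c_1}\cdots i_m^{c_m}$. Its positions are divided into $m$ consecutive *blocks*, of sizes $c_1,\dots,c_m$. We write $1_c=1_{\mathbf i^c}$, $S_c=\prod_kS_{c_k}$, and $H_c=\bigotimes_kH_{c_k}\subset1_cR_n1_c$. For a module $M$ set
$$P_M=\sum_c\frac{\dim 1_cM}{c_1!\cdots c_m!}\,t^c\in\mathbf N[t_1,\dots,t_m].$$
Let $\mathrm{supp}(M)$ be its set of exponents and $\Pi(M)$ its Newton polytope. Counting shuffles gives $P_{M\circ N}=P_MP_N$. If $P_M\ne0$ we define $[h:M]$, $a^\pm(M)$, $h^\pm(M)$ as in 0.1 and 0.3.

By [KL], the rule $f_{j_1}\cdots f_{j_n}\mapsto\dim1_{\mathbf j}M$ defines a linear form on the enveloping algebra, hence a function $\chi_M\in\mathbf C[U^-]$. The $\chi_M$ with $M$ simple form a basis of $\mathbf C[U^-]$. We have $P_M=\chi_M(y_{i_1}(t_1)\cdots y_{i_m}(t_m))$. For $\mathbf k=\mathbf Q$ this basis is dual to $\mathbf B$ [VV]. This defines $L_b$, and $P_{L_b}=P_b$.

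If $\mathbf i$ is as in 0.1, the products $y_{i_1}(t_1)\cdots y_{i_m}(t_m)$ are dense in $U^-$, so that

(a) *every nonzero module has nonempty support.*

**1.4.** Let $Y$ be a finite dimensional ungraded $R_n$-module over an extension field of $\mathbf k$. Let $Y_{\mathbf t}$ be the generalized eigenspace of $(x_1,\dots,x_n)$ with eigenvalues $\mathbf t=(t_1,\dots,t_n)$. We have $\tau_rY_{\mathbf t}\subset Y_{\mathbf t}+Y_{s_r\mathbf t}$.

Suppose that $\gamma\in\hat R_n$ and $\gamma D\in R_n$, where $D$ is a product of differences $x_r-x_{r'}$ with $t_r\ne t_{r'}$. Then $\gamma$ acts on $Y_{\mathbf t}$ as $(\gamma D)D^{-1}$. This is independent of $D$, which can be taken invariant under the stabilizer of $\mathbf t$. Identities in $\hat R_n$ therefore give identities of operators on $Y_{\mathbf t}$. In particular, if $w$ inverts no two positions with the same eigenvalue, then $w$ and $\varphi_w$ are isomorphisms $Y_{\mathbf t}\to Y_{w\mathbf t}$.

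We shall apply this when $Y$ is induced from a tensor product, the $x_r$ have a single eigenvalue on each factor, and these eigenvalues are distinct. By 1.2(a), the eigenspaces are then indexed by the shuffles, and the one indexed by $1$ is the tensor product itself.

## 2. Leading exponents

**2.1.** In 2.1–2.3 the sequence $\mathbf i$ is arbitrary. We write $y:a\to a'$ if $y\in S_n$ carries the word $\mathbf i^a$ to $\mathbf i^{a'}$. For a position $r$, let $k(r)$ be the number of the block of $a$ containing $r$, and $l(r)$ the number of the block of $a'$ containing $y(r)$. Then $i_{k(r)}=i_{l(r)}$.

Let $a^\wedge_k$ be the number of $r$ with $\min(k(r),l(r))=k$. Define $a^\vee_k$ in the same way with $\max$. Clearly
$$a^\wedge+a^\vee=a+a'.\tag{a}$$
We show:

(b) *We can write $y=y_2y_1$ with $y_1:a\to a^\wedge$ and $|y|=|y_2|+|y_1|$. The same holds with $a^\vee$ in place of $a^\wedge$.*

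Let $\mu(r)=\min(k(r),l(r))$. Let $y_1$ sort the positions by increasing $\mu$, keeping the order of positions with equal $\mu$. Then $y_1:a\to a^\wedge$. Suppose that $y_1$ inverts $r<r'$. Then $\mu(r)>\mu(r')$, while $k(r)\le k(r')$. This forces $l(r)>l(r')$, so that $y(r)>y(r')$. Thus every inversion of $y_1$ is an inversion of $y$, which means that the lengths add. The argument for $\max$ is the same. This proves (b).

By (b) and 1.2(a) we have
$$\tau_y1_a\in R_n1_{a^\wedge}R_n+R^{<|y|},\qquad\tau_y1_a\in R_n1_{a^\vee}R_n+R^{<|y|}.\tag{c}$$

**Proposition 2.2.** *Let $\prec$ be an order on $\mathbf Z^m$. Let $M$ be a simple $R_n$-module with nonempty support and let $a$ be the largest element of $\mathrm{supp}(M)$. Then $1_aM$ is a simple $H_a$-module, and $M$ is determined by $a$.*

Let $\mathcal J$ be the two-sided ideal of $R_n$ generated by the $1_c$ with $c\succ a$. It annihilates $M$. We claim that $H_a$ maps onto $1_a(R_n/\mathcal J)1_a$.

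It is enough to show that $\tau_y1_a$ is in the image for each $y:a\to a$. We use induction on $|y|$. If $y\in S_a$ there is nothing to prove. Otherwise $k(r)\ne l(r)$ for some $r$, so that $a^\wedge\ne a^\vee$. Since $a^\wedge+a^\vee=2a$, one of $a^\wedge,a^\vee$ is $\succ a$. By 2.1(c) we get $\tau_y1_a\in\mathcal J+1_aR^{<|y|}1_a$. The claim follows.

Now $1_aM$ is a simple module over $1_a(R_n/\mathcal J)1_a$, and it determines $M$. By 1.2(b), $H_a$ has only one graded simple module. The proposition is proved.

It follows that $t^a$ has coefficient $1$ in $P_M$, which proves 0.2(a) for simply laced $G$. It also follows that

(a) *a polynomial in the $x_r$ which is symmetric in each block acts on $1_aM$ by its constant term.*

**2.3.** From now on $<$ denotes the lexicographic order, so that $a=a^+(M)$ is the largest element of $\mathrm{supp}(M)$. We say that $y:a\to a'$ is *rightward* if $l(r)\ge k(r)$ for all $r$. If $y$ is not rightward then $a^\wedge>a$, so that $1_{a^\wedge}M=0$. From 2.1(c) we obtain:

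(a) *If $a=a^+(M)$ and $y:a\to a'$ is not rightward, then $\tau_yu\in R^{<|y|}u$ for all $u\in1_aM$.*

**2.4.** Every vertex of a lattice polytope is its largest lattice point for some order. Hence:

(a) *Suppose that finitely many polynomials over a field have distinct leading exponents for every order. Then the Newton polytope of any linear combination of them with nonzero coefficients is the convex hull of their Newton polytopes.*

Let $\mathbf i$ be as in 0.1. By (a) and 2.2, the functions on $U^-$ whose Newton polytope avoids a given half-space are spanned by some of the $\chi_M$. By duality this gives the assertion after Theorem 0.2. We also get:

(b) *If $M$ is simple, then $\Pi(M)$ is the smallest of the Newton polytopes of the functions in $\mathbf C[U^-]$ with lexicographic leading exponent $a^+(M)$.*

Indeed, $\chi_M$ must occur in any such function. Moreover, every leading exponent of a function is of the form $a^+(M)$. This describes the polytopes, and hence the integers $[h:b]$, by linear algebra, without reference to canonical bases. In particular:

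(c) *The set of polytopes $\Pi(M)$ with $M$ simple does not depend on $\mathbf k$.*

**2.5.** We prove 0.2(c). We may assume that $\xi$ is nonzero. Let $\xi^+\in\beta$ be the highest weight vector. By [L19, 3.4, 3.9], after scaling, $\xi$ has the following description. There are a reduced word $\mathbf i=(i_1,\dots,i_m)$, not necessarily of maximal length, and a partition $[1,m]=E'\sqcup E''$. For $k\in E''$ let
$$\ell_k(c)=c_k-\Big\langle i_k,\lambda-\sum_{l>k}c_li'_l\Big\rangle .$$
For $k\in[1,m+1]$ set
$$\Xi_k(t)=\sum_c\ \prod_{l\in E',\,l\ge k}t_l^{c_l}\cdot f_{i_k}^{(c_k)}\cdots f_{i_m}^{(c_m)}\xi^+,$$
where $c=(c_k,\dots,c_m)$ is subject to $\ell_l(c)=0$ for all $l\in E''$, $l\ge k$. Such a $c$ is determined by its coordinates in $E'$. Write $\Xi_1=\sum_{b\in\beta}Q_bb$. Then $\Xi_1(t)\in V^\bullet(K)$ for $t\in K^{E'}$, and there is $h\in\mathbf Z^{E'}$ such that $\xi_b$ is the minimum of $h\cdot c$ over the exponents $c$ of $Q_b$. We show:

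(a) *The nonzero $Q_b$ have distinct leading exponents for every order on $\mathbf Z^{E'}$.*

Let $k\in E''$. By [L19, 3.3], the raising operator $e_{i_k}$ kills $\Xi_{k+1}(t)$ for all $t$, so it kills each of its terms. Hence, if $f_{i_1}^{(c_1)}\cdots f_{i_m}^{(c_m)}\xi^+\ne0$ and $\ell_l(c)=0$ for all $l>k$ in $E''$, then $\ell_k(c)\le0$.

Order $\mathbf Z^m$ by comparing the values $\ell_k$ for decreasing $k\in E''$, and then the coordinates in $E'$ in the given order. If $b\in\beta$ and $Q_b\ne0$, the leading exponent of $P_b$ therefore has all $\ell_k=0$, and it restricts to the leading exponent of $Q_b$. Now (a) follows from 2.2.

Let $Q_b^h$ be the sum of the terms of $Q_b$ with $h\cdot c=\xi_b$. By (a), applied to an order refining $-h$, the nonzero $Q_b^h$ are linearly independent. For $s\in\mathbf R_{>0}^{E'}$ the vector
$$\Xi_1\big((s_k\varepsilon^{h_k})_k\big)=\sum_b\varepsilon^{\xi_b}\big(Q_b^h(s)+O(\varepsilon)\big)b$$
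lies over $\xi$. These vectors span the module in 0.2(c) modulo $\varepsilon$, so they generate it by Nakayama's lemma. Every vector over $\xi$ belongs to this module. This proves 0.2(c).

## 3. The intertwining operator

**3.1.** In this section $\mathbf i$ is as in 0.1, and $M,N$ are simple modules over $R_n,R_{n'}$. Let $M_z$ be $M\otimes\mathbf k[z]$, with $x_r$ acting as $x_r+z$ and $\deg z=2$. Set $X=M_z\circ N$ and $X'=N\circ M_z$. These are free $\mathbf k[z]$-modules. Let $w_*$ be the shuffle which moves the first $n'$ positions past the last $n$.

Over $\mathbf k(z)$, using 1.4, we define an $R_{n+n'}$-linear map $J$ from $X$ to $X'$ by
$$J(u\otimes v)=\varphi_{w_*}(v\otimes u).$$
It is well defined because $w_*^{-1}\varphi_{w_*}$ is invariant under $S_{n'}\times S_n$. Up to sign and a power of $z$, this is the R-matrix of [KKK]. Its entries are Laurent polynomials in $z$. We define $d(M,N)$ to be the least $d$ with $z^dJ(X)\subset X'$.

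**3.2.** For $\zeta\in\mathbf Z^{n'}$ and $j\ge0$, let $F_{\zeta,j}$ be the homogeneous part of degree $j$ in the $x_r$ of the power series $\prod_r(1-x_r)^{\zeta_r}$. Given $h\in\mathbf Z^m$ and $c\in\mathrm{supp}(N)$, put $\zeta_r=h_k$ for $r$ in the $k$-th block of $c$. On $1_cN$ we consider the operator
$$T_h=\prod_r(z-x_r)^{\zeta_r}=\sum_{j\ge0}z^{h\cdot c-j}F_{\zeta,j}.$$
Let $o(N,h)$ be the least exponent of $z$ which occurs in $T_h$ for some $c$. Since $F_{\zeta,0}=1$ and $T_{qh}=T_h^q$, we have
$$o(N,h)\le[h:N],\qquad o(N,qh)\ge q\,o(N,h)\quad(q\ge1).\tag{a}$$

**Proposition 3.3.** *We have $d(M,N)=-o(N,h^+(M))=-o(M,h^-(N))$.*

The proof occupies 3.4–3.7. We write $a=a^+(M)$, $h=h^+(M)$, $d=d(M,N)$.

**3.4.** Let $w(a',c')$ be the shuffle from $\mathbf i^{a'}\mathbf i^{c'}$ to $\mathbf i^{a'+c'}$ which puts the $k$-th block of $a'$ directly in front of the $k$-th block of $c'$. Fix $g\in\mathbf N^m$ with sum $n+n'$. Every shuffle is uniquely of the form $w=y\,w(a',c')$ with $a'+c'=g$ and $y\in S_g$, and the lengths add. We call $(a',c')$ the *type* of $w$. Then
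$$1_g\tau_w(u\otimes v)=\tau_y\tau_{w(a',c')}(1_{a'}u\otimes1_{c'}v).$$

Over $\mathbf k(z)$, the space $1_gX$ is a direct sum of $H_g$-modules $X^{a'}$. Here $X^{a'}$ is the sum of the eigenspaces in which the eigenvalue $z$ occurs $a'_k$ times in the $k$-th block, for each $k$. We define $X'^{a'}$ in the same way. Both vanish if $a'>a$. For $u\in1_{a'}M_z$, $v\in1_{c'}N$ we show:
$$(\tau_{w(a',c')}-\varphi_{w(a',c')})(u\otimes v)\in\sum_{a''>a'}X^{a''},\qquad
(\tau_{w(c',a')}-\varphi_{w(c',a')})(v\otimes u)\in\sum_{a''<a'}X'^{a''}.\tag{a}$$

Let $w=w(a',c')$. By 1.4, the first difference lies in the eigenspaces indexed by shuffles $w_1$ below $w$ in the Bruhat order. For these, $w_1(r)\le w(r)$ for all $r\le n$, with at least one strict inequality. Since $w$ sends these $r$ to the beginnings of their blocks, $w_1$ sends one of them to an earlier block and none to a later one. Hence the type $(a'',c'')$ of $w_1$ has $a''>a'$. For the second difference the same argument gives $c''>c'$, that is, $a''<a'$. This proves (a).

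Put $c=g-a$, $w=w(a,c)$, $w'=w(c,a)$ and
$$X_g=H_g\varphi_w(1_aM_z\otimes1_cN),\qquad X'_g=H_g\varphi_{w'}(1_cN\otimes1_aM_z).$$
(Both are $0$ if $c\notin\mathbf N^m$.) From (a) we deduce:

(b) *$\varphi_w=\tau_w$ on $1_aM_z\otimes1_cN$, so that $X_g\subset X\cap X^a$. Moreover, $X'_g$ is the image of $1_gX'$ under the projection to $X'^a$.*

In particular $X'_g=\sum_y\tau_y\varphi_{w'}(1_cN\otimes1_aM_z)$, where $yw'$ runs over the shuffles of type $(c,a)$. This sum is direct even over $\mathbf k(z)$, since $\tau_y\varphi_{w'}$ is $\varphi_{yw'}$ plus components in eigenspaces indexed by shorter shuffles. Hence:

(c) *If $\theta\in1_cN\otimes1_aM\otimes\mathbf k(z)$ and $\varphi_{w'}\theta\in X'_g$, then $\theta\in1_cN\otimes1_aM_z$.*

Write $ww_*=y_0w'$ with $y_0\in S_g$. For $u\in1_aM_z$, $v\in1_cN$ we show:
$$J\varphi_w(u\otimes v)=\pm y_0\,\varphi_{w'}(T_hv\otimes u).\tag{d}$$

The left side is $\varphi_w\varphi_{w_*}(v\otimes u)$. Let $x$ be a variable of $N$ in the $k$-th block of $c$, and let $x'$ be a variable of $M_z$ in the $l$-th block of $a$. The difference $x'-x$ occurs

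- in $\varphi_{w_*}$ with exponent $\eta_{i_ki_l}$, for all $k,l$;
- in $\varphi_w$ with exponent $\eta_{i_li_k}$, if $k<l$;
- in $\varphi_{w'}$ with exponent $\eta_{i_ki_l}$, if $k>l$.

Therefore, on $v\otimes u$,
$$\varphi_w\varphi_{w_*}=\pm y_0\varphi_{w'}\prod_{k=l}(x'-x)^{-1}\prod_{k<l}(x'-x)^{-i_k\cdot i_l}.$$
By 2.2(a) we may replace every $x'$ by $z$. The exponent of $z-x$ becomes $-a_k-\sum_{l>k}(i_k\cdot i_l)a_l=h_k$. This proves (d).

By (b) we have $z^dJ(X_g)\subset X'\cap X'^a\subset X'_g$. The element $y_0$ is invertible in $H_g$. So (c) and (d) show that $z^dT_h$ has no pole on $1_cN$. As $c$ is arbitrary,
$$d+o(N,h)\ge0.\tag{e}$$

**3.5.** We show:
$$1_gX\subset X_g+\sum_{g'>g}R_{n+n'}1_{g'}X.\tag{a}$$

Since $M$ is simple, $X$ is the union of the subspaces $X^{\le l}=R^{\le l}(1_aM_z\otimes N)$. We prove that $1_gX^{\le l}$ lies in the right side by induction on $l$. By 1.2(a), it is spanned modulo $1_gX^{\le l-1}$ by the vectors
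$$\tau_w(\tau_yu\otimes v),\qquad u\in1_aM_z,\quad v\in1_{c'}N,$$
where $w$ is a shuffle of type $(a',c')$, $y:a\to a'$, and $|w|+|y|=l$.

If $y$ is not rightward, such a vector lies in $X^{\le l-1}$ by 2.3(a), whose proof also applies to $M_z$. If $a'=a$, it lies in $X_g$. So assume that $y$ is rightward and $a'<a$. Then $g'=a+c'>g$.

An inversion of $w_1=w(a,c')$ consists of a position in a block $k'$ of $a$ and a position in a block $k<k'$ of $c'$. The permutation $w(y\times1)$ sends the first to a block $\ge k'$ of $g$ and the second to the block $k$. So it inverts them too. Hence $w(y\times1)=w_2w_1$ with the lengths adding. Modulo $X^{\le l-1}$ our vector is then $\tau_{w_2}\tau_{w_1}(u\otimes v)$, and $\tau_{w_1}(u\otimes v)\in1_{g'}X$. This proves (a).

**3.6.** Taking the coefficient of $\tau_{w_*}$ gives an $R_n\otimes R_{n'}$-linear map $X'\to M_z\otimes N$. Together with the forms of 1.2(c), it defines a $\mathbf k[z]$-bilinear pairing $(\,,):X\times X'\to\mathbf k[z]$ for which the $1_{\mathbf j},x_r,\tau_r$ are self-adjoint. The pairing is nondegenerate modulo $z$; this is the isomorphism between induction and coinduction [LV, Theorem 2.2]. Eigenspaces with different eigenvalues are orthogonal, so 3.4(b) gives
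$$(X_g,X'_g)\subset\mathbf k[z].\tag{a}$$

Let $B$ be the bilinear form on $\bar X=X/zX=M\circ N$ induced by $(\theta,z^dJ\theta')$. It is nonzero by the choice of $d$, and the $1_{\mathbf j},x_r,\tau_r$ are self-adjoint for it. Apply 1.3(a) to the image of $\bar X$ under $z^dJ$. We see that $B$ is nonzero on $1_g\bar X\times1_g\bar X$ for some $g$.

Take the largest such $g$. For $g'>g$ the submodule $R_{n+n'}1_{g'}\bar X$ lies in both kernels of $B$. Hence $B(X_g,X_g)\ne0$ by 3.5(a).

Suppose that $d+o(N,h)>0$. Then $z^dJ(X_g)\subset zX'_g$ by 3.4(d), so that $B(X_g,X_g)=0$ by (a). This is a contradiction. With 3.4(e), this proves the first equality of 3.3.

**3.7.** Reverse all words, and send $x_r\mapsto-x_{n+1-r}$, $\tau_r\mapsto\tau_{n-r}$. This identifies $R_n$ with the algebra defined by the transposed matrix $(\eta_{ji})$. Let $M^\dagger,N^\dagger$ correspond to $M,N$. Then $J$ becomes a map $N^\dagger\circ M^\dagger_{-z}\to M^\dagger_{-z}\circ N^\dagger$. After adding $z$ to all the $x_r$, this is the intertwining operator of the pair $(N^\dagger,M^\dagger)$. Thus $d(M,N)=d(N^\dagger,M^\dagger)$.

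The first equality of 3.3 for this pair and the reverse of $\mathbf i$ is the second equality for $(M,N)$. Proposition 3.3 is proved.

## 4. A Frobenius operation

**4.1.** To prove Theorem 0.6 it remains to see that the nilpotent terms $F_{\zeta,j}$, $j>0$, do not lower $o(N,h^+(M))$. For this we pass to characteristic $p$. In this section $\mathbf k=\mathbf F_p$, and $N$ is a simple $R_n$-module with nonempty support.

**Proposition 4.2.** *There is a simple $R_{pn}$-module $N^{(p)}$ such that $\Pi(N^{(p)})=p\,\Pi(N)$ and*
$$o(N^{(p)},ph)\le p^2\,o(N,h)\quad\text{for all }h\in\mathbf Z^m.$$

The proof is given in 4.7.

**4.3.** We label the $pn$ positions by the pairs $(r,t)$ with $r\in[1,n]$, $t\in[0,p-1]$, in lexicographic order. The positions with a given $r$ form the $r$-th *bundle*. Let $\Sigma=(S_p)^n$ be the group preserving each bundle and let $\omega$ be its longest element. For $\mathbf j\in I^n$ let $\tilde{\mathbf j}=j_1^p\cdots j_n^p$. For any $R_{pn}$-module $Y$ set
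$$\mathcal I(Y)=\bigoplus_{\mathbf j}\tau_\omega1_{\tilde{\mathbf j}}Y.$$
By 1.2(b), this is the image of an idempotent of degree $0$. So $\mathcal I$ is exact and commutes with change of scalars.

Let $u$ be an indeterminate of degree $2$ and put $\wp_{r,t}=x_{r,t}^p-u^{p-1}x_{r,t}$. Let $w_r$ be the permutation which exchanges the bundles $r,r+1$ and keeps the order within each. We attach an element $\tilde\gamma\in R_{pn}[u]$ to each of the following symbols $\gamma$:

- to $1_{\mathbf j}$, the idempotent $1_{\tilde{\mathbf j}}$;
- to $\tau_r1_{\mathbf j}$, the element $\tau_{w_r}1_{\tilde{\mathbf j}}$;
- to $x_r$, the product $\prod_t\wp_{r,t}$;
- to $F_{\zeta,j}$, the part of degree $pj$ in the $\wp_{r,t}$ of $\prod_{r,t}(1-\wp_{r,t})^{\zeta_r}$.

In each case $\deg\tilde\gamma=p^2\deg\gamma$, and $\tilde\gamma$ preserves $\mathcal I(Y)$. For the last two symbols this holds because $\tilde\gamma$ is a $\Sigma$-invariant polynomial. For the second we have $\tau_{w_r}\tau_\omega1_{\tilde{\mathbf j}}=\tau_\omega\tau_{w_r}1_{\tilde{\mathbf j}}$. This follows from the braid relations in $H_{2p}$ if $j_r=j_{r+1}$, and from $\tau_{w_r}1_{\tilde{\mathbf j}}=\varphi_{w_r}1_{\tilde{\mathbf j}}$ otherwise.

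For a product $\gamma$ of such symbols, let $\tilde\gamma$ be the corresponding product. We shall show:

(a) *If $\gamma$ has degree $0$, then $\mathrm{tr}(\tilde\gamma|_{u=0},\mathcal I(N^{\circ p}))=C\,\mathrm{tr}(\gamma,N)$ for some $C\in\mathbf F_p^*$.*

**4.4.** Consider $N_0\circ N_u\circ\cdots\circ N_{(p-1)u}$, formed over $\mathbf k[u]$, where $x_r$ acts on $N_{tu}$ as $x_r+tu$. Applying $\mathcal I$ gives a graded free $\mathbf k[u]$-module. The trace of $\tilde\gamma$ on it has degree $0$, so it is a constant. We may therefore compute the trace in 4.3(a) at $u=1$, that is, on $\mathcal I(Y)$ with $Y=N_0\circ N_1\circ\cdots\circ N_{p-1}$.

We have $Y=\bigoplus Y_{\mathbf t}$, where $\mathbf t\in\mathbf F_p^{pn}$ takes each value $n$ times. By 1.4, the shuffle permutations identify each $Y_{\mathbf t}$ with $N^{\otimes p}$, whose factors we index by $\mathbf F_p$. We write $x_r^{[t]},\tau_r^{[t]}$ for $x_r,\tau_r$ acting on the factor $t$.

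Suppose that the position $l\in[1,pn]$ is the $r$-th occurrence of $t$ in $\mathbf t$. Then $x_l$ acts on $Y_{\mathbf t}$ as $t+x_r^{[t]}$. If $t_{l+1}=t_l$, then $\tau_l$ acts as $\tau_r^{[t]}$. If $t_{l+1}\ne t_l$, then $s_l:Y_{\mathbf t}\to Y_{s_l\mathbf t}$ is the identity of $N^{\otimes p}$, and $\tau_l$ is given by the formula in 1.1.

Define $\sigma:Y_{\mathbf t}\to Y_{\mathbf t+(1,\dots,1)}$ by moving the factor $t$ to the place $t+1$. Then $\sigma^p=1$. By the description just given, $\sigma$ commutes with the idempotents and with the $\tau_l$, and $x_l\sigma=\sigma(x_l+1)$. So $\sigma$ commutes with $x_l^p-x_l$. Hence it preserves $\mathcal I(Y)$ and commutes with every $\tilde\gamma$.

**4.5.** The space $\mathcal I(Y)$ is a direct sum indexed by the $\Sigma$-orbits of sequences $\mathbf t$, and $\sigma$ permutes the summands. Just one orbit is fixed, namely the one in which every bundle carries each element of $\mathbf F_p$ once. Let $\mathcal I_0$ be the corresponding summand. Let $\mathbf t^0$ be the sequence with value $t$ at $(r,t)$.

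By 1.2(b), the map $v\mapsto\sum_{w\in\Sigma}wv$ identifies
$$\bigoplus_{\mathbf j}1_{\tilde{\mathbf j}}Y_{\mathbf t^0}=\bigoplus_{\mathbf j}(1_{\mathbf j}N)^{\otimes p}$$
with $\mathcal I_0$. Here $\sigma$ acts by rotating the factors. Let $D_r=\prod_{t\ne t'}(x_{r+1,t'}-x_{r,t})$. It acts on $Y_{\mathbf t^0}$ as a polynomial in the $x^{[t]}_r,x^{[t]}_{r+1}$ which is invariant under rotation and has nonzero constant term. The same holds for $D_r^{-1}$, since these variables are nilpotent. We show:

(a) *The component of $\tau_{w_r}1_{\tilde{\mathbf j}}$ from $\mathcal I_0$ to $\mathcal I_0$ is $\pm(\tau_r1_{\mathbf j})^{\otimes p}D_r^{\eta}$, where $\eta=\eta_{j_rj_{r+1}}$.*

Let $s^{[t]}$ be the transposition of $(r,t)$ and $(r+1,t)$, and let $\delta_t=x_{r+1,t}-x_{r,t}$. We compute in $\hat R_{pn}1_{\tilde{\mathbf j}}$.

Assume first that $j_r\ne j_{r+1}$. Then $\tau_r^{[t]}$ is given on $Y_{\mathbf t^0}$ by $s^{[t]}\delta_t^\eta$, and
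$$\tau_{w_r}=\varphi_{w_r}=\prod_t(s^{[t]}\delta_t^\eta)\,D_r^\eta .$$
Since $\varphi_{w_r}$ commutes with $\sum_{w\in\Sigma}w$, (a) follows.

Assume next that $j_r=j_{r+1}$. Then $\tau_r^{[t]}$ is given by $(1+s^{[t]})\delta_t^{-1}$. Let $\Sigma'\supset\Sigma$ be the group obtained by merging the bundles $r$ and $r+1$. Let $\Sigma''$ be the set of $w\in\Sigma'$ which keep $(r,t)$ in front of $(r+1,t)$ for all $t$. Now $w_r\omega$ is the longest element of $\Sigma'$. Using 1.2(b) for both $\Sigma$ and $\Sigma'$, we get
$$\tau_{w_r}\sum_{w\in\Sigma}w=\pm\Big(\sum_{w\in\Sigma'}w\Big)\prod_t\delta_t^{-1}\,D_r^{-1}=\pm\Big(\sum_{w\in\Sigma''}w\Big)\prod_t\tau_r^{[t]}\,D_r^{-1}.$$
The $w\in\Sigma''$ with $w\mathbf t^0\in\Sigma\mathbf t^0$ are exactly the elements of $\Sigma$. This proves (a).

**4.6.** Choose a basis $(v_\alpha)$ of $N$ adapted to the summands $1_{\mathbf j}N$. The tensor products of these vectors give a basis of $\mathcal I_0$. Extend it to a basis of $\mathcal I(Y)$ which is adapted to the summands in 4.5 and is permuted by $\sigma$. The fixed basis vectors are the $v_\alpha^{\otimes p}$.

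For an operator $A$ commuting with $\sigma$, let $\mathrm{Br}(A)\in\mathrm{End}(N)$ be the submatrix of $A$ on the fixed basis vectors. Since all other orbits have $p$ elements,
$$\mathrm{Br}(AA')=\mathrm{Br}(A)\,\mathrm{Br}(A'),\qquad\mathrm{tr}\,A=\mathrm{tr}\,\mathrm{Br}(A).$$
Moreover $\mathrm{Br}(A)$ depends only on the component $\mathcal I_0\to\mathcal I_0$ of $A$. If this component is $A_1^{\otimes p}$ then $\mathrm{Br}(A)=A_1$, because $\mathbf k=\mathbf F_p$.

Let $D$ be a polynomial in the $x_r^{[t]}$ which is invariant under rotation. It is a linear combination of invariant monomials and of sums over free orbits of monomials. The latter are killed by $\mathrm{Br}$, and also by the substitution $x_r^{[t]}\mapsto x_r$. So this substitution turns $D$ into $D^\flat(x_1^p,\dots,x_n^p)$ for some polynomial $D^\flat$, and $\mathrm{Br}(D)=D^\flat(x_1,\dots,x_n)$. Using this and 4.5(a), we find
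$$\mathrm{Br}(1_{\tilde{\mathbf j}})=1_{\mathbf j},\qquad\mathrm{Br}(\tau_{w_r}1_{\tilde{\mathbf j}})=\tau_r1_{\mathbf j}\,U(x_1,\dots,x_n),$$
$$\mathrm{Br}(\tilde x_r)=x_r^p-x_r,\qquad\mathrm{Br}(\tilde F_{\zeta,j})=F_{\zeta,j}(x_1^p-x_1,\dots,x_n^p-x_n),$$
where $U$ is a polynomial with $U(0)\ne0$.

In each case $\mathrm{Br}(\tilde\gamma)$ is a nonzero multiple of $\gamma$ plus terms of higher degree. The same then holds for products. Operators of positive degree have trace $0$ on $N$. This proves 4.3(a).

**4.7.** We prove Proposition 4.2. Let $a=a^+(N)$. By 2.2, $t^{pa}$ has coefficient $1$ in $P_{N^{\circ p}}=P_N^p$. So exactly one composition factor of $N^{\circ p}$ has $pa$ in its support. We call it $N^{(p)}$. Clearly $\Pi(N^{(p)})\subset p\,\Pi(N)$.

Let $h,c,\zeta$ be as in 3.2 and suppose that $F_{\zeta,j}1_c\ne0$ on $N$. By 1.2(c) there are products $A,A'$ of the generators $1_{\mathbf j},x_r,\tau_r1_{\mathbf j}$ such that
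$$\gamma=1_aAF_{\zeta,j}1_cA'$$
has nonzero trace on $N$. Then $\gamma$ has degree $0$. By 4.3(a) and the exactness of $\mathcal I$, the element $\tilde\gamma|_{u=0}$ is nonzero on some composition factor of $N^{\circ p}$. It contains the factor $1_{pa}$, so this composition factor is $N^{(p)}$. Hence $\tilde F_{\zeta,j}|_{u=0}$ is nonzero on $1_{pc}N^{(p)}$.

Taking $j=0$ we get $p\,\mathrm{supp}(N)\subset\mathrm{supp}(N^{(p)})$. This proves the equality of polytopes.

In general, $\tilde F_{\zeta,j}|_{u=0}$ is the part of degree $p^2j$ in the $x_{r,t}$ of
$$\prod_{r,t}(1-x_{r,t}^p)^{\zeta_r}=\prod_{r,t}(1-x_{r,t})^{p\zeta_r}.$$
This is the coefficient of $z^{p^2(h\cdot c-j)}$ in $T_{ph}$ on $1_{pc}N^{(p)}$. Choosing $c,j$ with $h\cdot c-j=o(N,h)$, we obtain the inequality in 4.2.

## 5. Poles and reciprocity

**5.1.** Let $\mathbf i$ be as in 0.1. For simple modules $M,N$ over $\mathbf k$ we show:
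$$d(M,N)=-[h^+(M):N]=-[h^-(N):M].\tag{a}$$
By 3.7 it is enough to prove the first equality. Put $h=h^+(M)$, $h'=h^-(N)$. By 3.3 and 3.2(a) we have $d(M,N)\ge-[h:N]$.

Assume first that $\mathbf k=\mathbf F_p$. Choose a power $q$ of $p$ such that all $x_r^q$ vanish on $N$. Then $T_{qh}=z^{qh\cdot c}$ on $1_cN$, so that $o(N,qh)=q[h:N]$.

Iterating 4.2 gives simple modules $M^{(q)},N^{(q)}$ with $h^+(M^{(q)})=qh$, $h^-(N^{(q)})=qh'$ and $o(N^{(q)},qh)\le q^2o(N,h)$. We now use the two equalities of 3.3 in turn, together with 3.2(a):
$$\begin{aligned}
q^2d(M,N)=-q^2o(N,h)&\le-o(N^{(q)},qh)=d(M^{(q)},N^{(q)})=-o(M^{(q)},qh')\\
&\le-q\,o(M^{(q)},h')=q\,d(M^{(q)},N)=-q\,o(N,qh)=-q^2[h:N].
\end{aligned}$$
This proves (a) over $\mathbf F_p$.

Now let $\mathbf k=\mathbf Q$. Choose homogeneous bases of $M,N$ and reduce the matrices of the generators modulo a large prime $p$. The reductions are simple, since by 1.2(c) the generators still generate the full matrix algebras. The ranks of the idempotents $1_{\mathbf j}$ are unchanged, and the leading coefficient of $J$ stays nonzero. Hence (a) over $\mathbf Q$ follows from (a) over $\mathbf F_p$.

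This proves Theorem 0.6, and Theorem 0.4 for simply laced $G$. For prime $n$, the existence in 0.2(b) follows from 4.2 and 2.4(c). The general case follows by factoring $n$. Uniqueness follows from 0.2(a).

**5.2.** We record three consequences of 5.1(a). The last one also uses $P_{N\circ N'}=P_NP_{N'}$.

(a) *Match the simple modules over $\mathbf Q$ and over $\mathbf F_p$ by their polytopes. Then $d(M,N)$ does not depend on the characteristic.*

(b) *For $b,b'\in\mathbf B$ and $n,n'\ge1$ we have $d(L_{b^{(n)}},L_{b'^{(n')}})=nn'\,d(L_b,L_{b'})$.*

(c) *If $M,N,N'$ are simple, the maximum of $d(M,S)$ over the composition factors $S$ of $N\circ N'$ is $d(M,N)+d(M,N')$.*

**5.3.** Now let $(i\cdot j)$ be any symmetric generalized Cartan matrix. The definitions in 1.1, the facts in 1.2 and the identity $P_{M\circ N}=P_MP_N$ remain valid [R], [KKKO].

In the proof of 5.1(a), finite type and the choice of $\mathbf i$ were used only through 1.3(a). The numbers $p,q$ depend only on $M,N$, so 1.3(a) is needed only for words of bounded length. It holds for these as soon as $\mathbf i$ contains each of them as a subsequence. Hence 5.1(a) holds for all such $\mathbf i$.

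This can be stated without long sequences. Call $\mathbf j$ a *word of $M$* if $1_{\mathbf j}M\ne0$. Choose $\mathbf i$ and $a$ so that $\mathbf i^a$ is a word of $M$, and each $a_k$ is the largest integer for which $i_1^{a_1}\cdots i_k^{a_k}$ begins a word of $M$.

(a) *For any simple $M,N$, the pole order $d(M,N)$ is the maximum of $\{c,a\}$ over all $c\in\mathbf N^m$ such that $\mathbf i^c$ begins a word of $N$.*

Indeed, append a long sequence to $\mathbf i$. Then $a^+(M)=(a,0)$, and $h^+(M)$ vanishes on the new coordinates. The projection of $\mathrm{supp}(N)$ to the old coordinates is the set of $c$ described in (a).

## 6. The non-simply laced case

**6.1.** It remains to prove 0.2(a), 0.2(b) and 0.4 when $G$ is almost simple of type $B,C,F$ or $G$, since these statements pass to products. Let $p\in\{2,3\}$ be the ratio of the squared root lengths. Put $d_i=p$ if $i'$ is long and $d_i=1$ if $i'$ is short.

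We use the construction of $\mathbf B$ in [L93, Ch. 12–14]. There is a simply laced group $\dot G$ with a diagram automorphism $\delta$ whose set of orbits is $I$. The orbit $i$ consists of $d_i$ mutually orthogonal vertices, and
$$\sum_{j\in i,\ j_1\in i_1}j\cdot j_1=d_i\langle i,i_1'\rangle .$$
We mark objects attached to $\dot G$ by a dot. Replacing each $i_k$ by the vertices in its orbit gives a reduced expression $\dot{\mathbf i}$, of length $\dot m$, of the longest element for $\dot G$. Now $\delta$ permutes the coordinates of $\mathbf R^{\dot m}$, and we identify the fixed subspace with $\mathbf R^m$. We have $\dot\Pi(\delta b)=\delta\dot\Pi(b)$ for $b\in\dot{\mathbf B}$.

The construction identifies $\mathbf B$ with $\dot{\mathbf B}^\delta$ [L93, 14.4.9] and gives the following.

(a) *For $b\in\mathbf B$ and $c\in\mathbf N^m$, the coefficient of $t^c$ in $P_b$ is the trace of an automorphism of finite order of a vector space whose dimension is the corresponding coefficient of $\dot P_b$.*

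**6.2.** Let $b\in\mathbf B$. The polytope $\dot\Pi(b)^\delta$ is the image of $\dot\Pi(b)$ under averaging over $\delta$. We show:

(a) *The face $\Phi$ of $\dot\Pi(b)$ which lies over a vertex of $\dot\Pi(b)^\delta$ is a single point. The vertices $\dot a^\pm(b)$ are fixed by $\delta$.*

Let $M=L_b$ and let $a,a'\in\mathrm{supp}(M)$. Choose $y:a\to a'$ of minimal length with $\tau_y1_aM\ne0$. By 2.1(c), both $a^\wedge$ and $a^\vee$ lie in $\mathrm{supp}(M)$. Let $\kappa$ be the linear form on $\mathbf R^{\dot m}$ with coefficient $k$ on all coordinates coming from $i_k$. It is $\delta$-invariant.

Suppose that $a,a'\in\Phi$. By 2.1(a) we have $a^\wedge,a^\vee\in\Phi$, so that $\kappa(a^\wedge)=\kappa(a^\vee)$. Hence, for each $r$, the blocks $k(r)$ and $l(r)$ come from the same letter of $\mathbf i$. They carry the same vertex, so they coincide. Thus $a=a'$.

Now take $a=\dot a^+(b)$ and $a'=\delta a$. By 2.3(a), $y$ is rightward. Since $\kappa(a)=\kappa(a')$, we again get $k(r)=l(r)$ for all $r$, so that $a=a'$. The case of $\dot a^-(b)$ follows by 3.7. This proves (a).

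By (a), every vertex of $\dot\Pi(b)^\delta$ is a vertex of $\dot\Pi(b)$, so it has coefficient $1$ in $\dot P_b$. From 6.1(a) we deduce that
$$\Pi(b)=\dot\Pi(b)^\delta,\qquad a^\pm(b)=\dot a^\pm(b),$$
and that the coefficients of $P_b$ at the vertices are $\pm1$.

Given an order on $\mathbf Z^m$, extend it to $\mathbf Q^m$. Order $\mathbf Z^{\dot m}$ by comparing averages first, and then lexicographically. By (a), $P_b$ and $\dot P_b$ have the same leading exponent. So 0.2(a) for $G$ follows from 0.2(a) for $\dot G$.

The element of $\dot{\mathbf B}$ with polytope $n\dot\Pi(b)$ is unique, hence fixed by $\delta$. This gives 0.2(b) and completes the proof of Theorem 0.2.

**6.3.** Let $D$ be the diagonal matrix with entries $d_{i_1},\dots,d_{i_m}$. We show:

(a) *For each $b'\in\mathbf B^\vee$ there is $b_1\in\mathbf B$ with $D\,\Pi(b_1)=p\,\Pi(b')$.*

In characteristic $p$ there are special isogenies $G\to G^\vee$ and $G^\vee\to G$, given by $y_i(t)\mapsto y_i(t^{p/d_i})$ and $y_i(t)\mapsto y_i(t^{d_i})$ respectively [St, §10]. The basis dual to $\mathbf B$ is a basis of the coordinate ring of $U^-$ over $\mathbf Z$. Hence, modulo $p$, the polynomial $P_{b'}((t_k^{p/d_{i_k}})_k)$ is a linear combination of the $P_b$.

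By 0.2(a), reduction modulo $p$ does not change the Newton polytopes. By 2.4(a), some $b_1$ occurring in this combination satisfies $\Pi(b_1)\subset pD^{-1}\Pi(b')$, and the two polytopes have the same lexicographically largest vertex. In the same way the second isogeny gives $b_2\in\mathbf B^\vee$ with
$$\Pi(b_2)\subset D\,\Pi(b_1)\subset p\,\Pi(b'),\qquad a^+(b_2)=p\,a^+(b').$$
By 0.2(a) and 0.2(b) for $G^\vee$, we have $b_2=b'^{(p)}$. So both inclusions are equalities. This proves (a).

**6.4.** The form $\{\,,\}$ of $\dot G$ is $\delta$-invariant, and on fixed vectors it is $(c,a)\mapsto\{Dc,a\}$. A $\delta$-invariant linear form has the same maximum on $\dot\Pi(b)$ as on $\Pi(b)$.

Let $b\in\mathbf B$, $b'\in\mathbf B^\vee$, and let $b_1$ be as in 6.3(a). Theorem 0.4 for $\dot G$ and the pair $(b,b_1)$ gives
$$\max_{c\in\Pi(b_1)}\{Dc,a^+(b)\}=\max_{a\in\Pi(b)}\{Da^-(b_1),a\}.$$
By 6.3(a), the left side is $-p\,[h^+(b):b']$ and the right side is $-p\,[h^-(b'):b]$. Theorem 0.4 is proved.
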